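\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Local lifting over a fixed ring]{The Local Lifting Problem in Characteristic Two over a Fixed Ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic two. Weaver proved that every $D_4$-extension of $k[[T]]$ lifts to characteristic zero. We prove that, for every dihedral $2$-group $G$, all $G$-extensions of $k[[T]]$ lift over one and the same finite extension of $W(k)$, however large their ramification breaks are. The same holds for cyclic groups and, answering a question of Obus, for $A_4$. It therefore holds for every local Oort group in characteristic two. We also show that $W(k)[\sqrt{-1}]$ does not suffice for $D_4$.
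\end{abstract}
\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic two, and $D_N$ is the dihedral group of order $2N$. By a theorem of Weaver \cite{Wea}, each $D_4$-extension of $k[[T]]$ lifts over some finite extension of the Witt ring $W(k)$, which may vary with the $D_4$-extension. The aim of this paper is to replace $D_4$ by an arbitrary dihedral $2$-group, and at the same time to make the ring depend only on the group.

\subsection{The Global and Local Lifting Problems}

Let $R$ be a finite extension of $W(k)$, by which we always mean a discrete valuation ring. A faithful action of a finite group $G$ on a smooth proper $k$-curve \emph{lifts over $R$} if it is the special fiber of an action on a smooth proper $R$-curve. A $G$-extension $k[[Z]]|k[[T]]$ \emph{lifts over $R$} if it is the reduction of a $G$-extension $R[[Z]]|R[[T]]$. One calls $G$ an \emph{Oort group} for $k$ if each action on a curve lifts over some $R$. A cyclic-by-$2$ group $G$ is a \emph{local Oort group} for $k$ if each $G$-extension of $k[[T]]$ does so. The two problems are linked as follows.

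\begin{thm}[Local-to-Global Principle; see {\cite[Theorem 3.1]{ObS}}]\label{lg}
An action on a curve lifts over $R$ if and only if the action of each inertia group on the corresponding complete local ring lifts over $R$.
\end{thm}

We recall what is known, in any characteristic $p$. By work of Chinburg, Guralnick and Harbater \cite{CGH11} and of Brewis and Wewers \cite{BrW}, a local Oort group is cyclic, or $D_{p^n}$, or (for $p=2$) $A_4$. Cyclic groups are local Oort by Obus--Wewers \cite{OW} and Pop \cite{Pop}. For odd $p$, so is every $D_{p^n}$; see Hayashi \cite{Hay} and Kalita--Ray \cite{KR}, who build on \cite{BoW,ObG}. For $p=2$, Pagot \cite{Pag} treated $D_2$, Obus \cite{ObA} treated $A_4$, and Weaver, starting from examples of Brewis \cite{Bre}, treated $D_4$. None of these results covers $D_{2^n}$ for $n\ge 3$.

\subsection{The Ring of a Lift}

We consider the following sharper question.

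\begin{problem}\label{prob}
Given $G$, is there a single finite extension of $W(k)$ over which all $G$-extensions of $k[[T]]$ lift?
\end{problem}

Green and Matignon \cite{GM} showed that a cyclotomic ring suffices for cyclic groups of order not divisible by $p^3$, and Obus posed the problem for $A_4$ at the end of \cite{ObA}. Weaver's induction passes through a number of equicharacteristic deformations that grows with the ramification breaks, and it gives no control of the ring. We solve Problem~\ref{prob} in characteristic two.

\begin{thm}\label{main}
Let $G$ be a dihedral $2$-group, a cyclic group, or $A_4$. There is a finite extension $R_G$ of $W(k)$ over which every $G$-extension of $k[[T]]$ lifts.
\end{thm}

By \cite{CGH11,BrW}, no other cyclic-by-$2$ group has this property. The substance of the theorem is the dihedral case, whose proof has three parts. In Sections~\ref{central} and~\ref{families} we construct finitely many algebraic families of lifts of extensions with small breaks. In Section~\ref{defsec} we deform an arbitrary dihedral extension over $k[[\mu]]$, in one step, into pieces with small breaks. The number of pieces is unbounded, but all denominators are bounded in terms of the group. In Section~\ref{mainsec} we replace $\mu$ by the uniformizer of a fixed, highly ramified ring and assemble the lifts of the pieces.

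Lifting one layer at a time is the strategy of \cite{GM,OW}, and the use of equicharacteristic deformations is due to Pop \cite{Pop}. The comparison of $k[[\mu]]$ with highly ramified rings goes back to Krasner and Deligne.

\section{Preliminary Definitions and Background}\label{prelim}

In this section $R$ is a complete discrete valuation ring of characteristic zero, with uniformizer $\pi$ and perfect residue field $\kappa\supseteq k$. We fix $n\ge1$ and put $N=2^n$.

\subsection{The Disc and Its Boundary}

Let $O_T$ be the $\pi$-adic completion of $R[[T]][T^{-1}]$. It is a discrete valuation ring with residue field $\kappa((T))$. A bar denotes reduction, and for $f\in R[[T]]$ we write $\deg f=\ord_T\bar f$. Braces denote restricted power series. We use the standard factorization
\begin{equation}\label{motzkin}
O_T^\times=T^{\Z}\times R[[T]]^\times\times\bigl(1+\pi T^{-1}R\{T^{-1}\}\bigr),
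\end{equation}
whose last component we call the \emph{outer factor}. Points and roots always mean geometric points of the open unit disc.

\begin{thm}[Different Criterion, {\cite[I.3.4]{GM}}]\label{diff}
Suppose that $\pi$ is inert in a Galois extension of $\Frac R[[T]]$, with totally ramified separable residue extension $L|\kappa((T))$. The degree of the different on the generic fiber is at least that of $L|\kappa((T))$. Equality holds if and only if the normalization of $R[[T]]$ is a lift of $L$.
\end{thm}

\subsection{Artin--Schreier--Witt Theory}

We write Witt vectors as $w=(w_1,\dots,w_n)$ and put $\wp w=(w_i^2)_i-w$. Addition is isobaric when $w_i$ has weight $2^i$. Hence bounds $v(w_i)\ge -a_i$ with $a_{i+1}\ge 2a_i$ survive sums of any length. If a ring is the direct sum of two (non-unital) subrings, its group of Witt vectors is the direct sum of theirs, the components being computed one coordinate at a time. In particular a Witt vector has a \emph{principal part} at each pole, which inherits such bounds.

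A vector over $\kappa((T))$ is in \emph{standard form} if each $w_i$ is a polynomial in $T^{-1}$ with only odd exponents. Every vector over $T^{-1}\kappa[T^{-1}]$ is equivalent modulo $\wp$ to one in standard form, and so is every vector over $\kappa((T))$ if $\kappa$ is algebraically closed. Let $w$ be in standard form with $w_1\neq0$. The equation $\wp y=w$ defines a $\Z/N$-extension with upper breaks $u_i=\max_{l\le i}2^{i-l}\deg_{T^{-1}}w_l$ (see \cite[Section 2]{ObG}), whose different has degree $\sum 2^{i-1}(u_i+1)$. Applying Theorem~\ref{diff} to this extension and its quotients gives the following.

\begin{cor}\label{count}
Suppose that $y^N=f$ has this residue extension at $\pi$. It defines a lift if and only if, for each $i$, there are at most $u_i+1$ points at which the order of $f$ is not divisible by $2^i$. There are then exactly $u_i+1$.
\end{cor}

The next lemma is a crude substitute for the Kummer--Artin--Schreier--Witt theory of Sekiguchi and Suwa. Let $R_0$ be a finite extension of $W(k)$ containing $\zeta_N$, with uniformizer $\pi_0$. We shall enlarge it finitely many times. In a field, write $f\sim f'$ if $f/f'$ is an $N$th power.

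\begin{lem}\label{theta}
There are $\epsilon>0$ and $\Theta\in1+\pi_0R_0[w_1,\dots,w_n]$, with $\Theta(0)=1$, such that the following hold in every complete valued extension of $\Frac R_0$.
\begin{enumerate}
\item If $w$ is integral, then $y^N=\Theta(w)$ is the unramified torsor lifting $\wp y=\bar w$. In particular $\Theta(w)\sim1$ if $\bar w=0$.
\item If $v(w_i),v(w'_i)\ge-2^i\epsilon\, v(2)$ for all $i$, then $\Theta(w)$ reduces to $1$, and
\[\Theta(w+w')\sim\Theta(w)\Theta(w'),\qquad \Theta(\wp w)\sim1.\]
\end{enumerate}
\end{lem}

\begin{proof}
The torsor $\wp y=w$ over $k[w]$ lifts uniquely to $R_0\{w\}$. As Tate algebras are factorial, its generic fiber is given by a root of a unit $\Theta_0$. The fiber over $w=0$ is trivial, so we may take $\Theta_0(0)=1$, and then $\Theta_0\equiv1\pmod{\pi_0}$. Torsors with isomorphic reductions are isomorphic. Therefore $\Theta_0(w+w')=\Theta_0(w)\Theta_0(w')U^N$ and $\Theta_0(\wp w)=V^N$ with $U,V\in1+\pi_0R_0\{w,w'\}$. Replace $\Theta_0,U,V$ by polynomials congruent to them modulo $N^3$. We obtain polynomial identities modulo $N^3$. Since $1+x\sim1$ whenever $v(x)>v(2N)$, the lemma follows for small $\epsilon$.
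\end{proof}

\section{Dihedral Extensions in Characteristic Two}\label{dihsec}

Let $\kappa$ be algebraically closed, and let $\kappa((z))|\kappa((T))$ be a separable quadratic extension with involution $\tau$. We take $T=z\,\tau z$, so that $z^2+Qz+T=0$ with $Q=z+\tau z$. Put $m=\ord_TQ\ge1$. The different has degree $2m$.

A $\Z/N$-extension $\wp y=w$ of $\kappa((z))$ is a $D_N$-extension of $\kappa((T))$, with the rotations fixing $z$, if and only if
\begin{equation}\label{dih}
w+\tau w=\wp c\quad\text{for some }c\in W_n(\kappa((T))).
\end{equation}
Indeed, given $c$, the rule $y\mapsto c-y$ extends $\tau$ to a reflection. Given a reflection $s$, the vector $c=y+sy$ is invariant. The $i$th coordinate of \eqref{dih} reads
\begin{equation}\label{coord}
w_i+\tau w_i=c_i^2+c_i+r_i .
\end{equation}
Here $r_1=0$, and $r_i$ is a universal polynomial in the $w_l,\tau w_l,c_l,c_l^2$ with $l<i$, symmetric in $w$ and $\tau w$. It has weight $2^i$ when these four quantities are given weight $2^l$. Its only monomial in $w_{i-1},\tau w_{i-1}$ alone is their product.

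\begin{lem}\label{breaks}
Suppose that $w$ is in standard form, that $w_1\ne0$, and that \eqref{dih} holds. Then each $w_i$ is nonzero, say of pole order $2d_i-1$ in $z$. For $i\ge2$,
\[\ord_Tr_i=1-2d_{i-1}\qquad\text{and}\qquad d_i\ge2d_{i-1}+m-1.\]
In particular the upper breaks over $\kappa((z))$ are the numbers $2d_i-1$.
\end{lem}

\begin{proof}
If $w_l\ne0$, then $T^{d_l}w_l=p+qz$ with $p,q\in\kappa[[T]]$ and $q$ a unit. Hence $\ord_T(w_l+\tau w_l)=m-d_l$. Assume the lemma below $i$. By \eqref{coord}, for $l<i$ both $c_l$ and $c_l^2$ have pole order less than $2d_l-1$ in $z$. Moreover $(2d_l-1)/2^l$ increases strictly with $l$. So $w_{i-1}\tau w_{i-1}$ has a larger pole than every other monomial of $r_i$, which gives the first formula. As this pole order is odd in $T$, the right side of \eqref{coord} has pole order at least $2d_{i-1}-1$. Thus $w_i\neq0$ and $d_i-m\ge2d_{i-1}-1$.
\end{proof}

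\section{Lifting a Central Layer}\label{central}

\subsection{Preparatory Lemmas}

Let $R$ be as in Section~\ref{prelim}, and let $\Lambda_Z=R[[Z]]$ over $\Lambda=R[[T]]$ be a lift of a totally ramified Galois extension $L|\kappa((T))$. Then $O_Z$ is unramified over $O=O_T$. Let $\varpi^2=\pi$, and let $\sharp$ denote base change to $R[\varpi]$. We write $x^*$ for the conjugate of $x$ under $\varpi\mapsto-\varpi$, and $\Nm x=xx^*$. Note that $x+x^*$ is divisible by $2\varpi^i$ if $x$ is divisible by $\varpi^i$.

\begin{lem}\label{integral}
If $x\in O_Z^\sharp$ and $\Nm x\in\Lambda_Z+4O_Z$, then $x\in\Lambda_Z^\sharp+2O_Z^\sharp$.
\end{lem}

\begin{proof}
Suppose that $x=\lambda+\varpi^ix'$, where $\lambda\in\Lambda_Z^\sharp$ and $\varpi^i$ properly divides $2$. Then $\Nm x\equiv\Nm\lambda+\pi^ix'^2\pmod{\varpi^{2i+1}}$. Hence $\bar x'\in\kappa[[Z]]$, and we can increase $i$.
\end{proof}

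\begin{lem}\label{dual}
Let $\mathcal M\subseteq O^\sharp$ be a $\Lambda^\sharp$-module containing $\Lambda^\sharp+2\varpi O^\sharp$. Suppose that $\{\bar x\mid x\in O^\sharp,\ 2x\in\mathcal M\}=T^{-r}\kappa[[T]]$. Then $p\mathcal M\subseteq\Lambda^\sharp+2\varpi O^\sharp$ for some $p\in\Lambda^\sharp$ of degree $r$.
\end{lem}

\begin{proof}
The ring $S=\Lambda^\sharp/2\varpi$ is Gorenstein of dimension one. Put $M=\mathcal M/2\varpi O^\sharp$, and let $M_0=2T^{-r}\kappa[[T]]\subseteq M$. Filter $M$ by the valuation of $O^\sharp$. Each graded piece embeds in $M_0$, so $M$ is finitely generated. The quotient $M/M_0$ embeds in $O^\sharp/2$ and thus has no $T$-torsion. Hence $\operatorname{Ext}^1_S(M/M_0,S)=0$. The map $T^r\colon M_0\to S$ therefore extends to $M$. The extension is multiplication by the image $p$ of $1$, and $\bar p=T^r$.
\end{proof}

\subsection{The Extension Step}

Let $\widetilde\Gamma$ be a cyclic $2$-group of order at least four or a dihedral $2$-group of order at least eight. In the dihedral case assume that $\kappa$ is algebraically closed. Let $\Gamma$ be the quotient by the central subgroup of order two. A \emph{prolongation} of a $\Gamma$-extension is a $\widetilde\Gamma$-extension inducing it. Any two prolongations differ by a quadratic character of the base field.

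\begin{prop}\label{step}
Suppose that $\Lambda_Z|\Lambda$ has group $\Gamma$, that it has an $R$-rational branch point, and that its generic fiber has a prolongation with no new branch points. Then every prolongation $\widetilde L$ of $L$ has a lift over $R[\varpi]$ that contains $\Lambda_Z^\sharp$.
\end{prop}

\begin{proof}
\emph{Numerical data.} Let $g=|\Gamma|$ and $\delta=\deg(dT/dZ)$. For a prolongation $L'$ of $L$, let $\ell(L')$ be the break of $L'|L$, and let $\nu(L')$ be the largest upper break of $L'|\kappa((T))$. Every nontrivial normal subgroup of $\widetilde\Gamma$ contains the central involution, so Herbrand's formula \cite[IV]{Ser} gives
\begin{equation}\label{herb}
g(\nu(L')+1)=\ell(L')+1+\delta .
\end{equation}
Let $\nu+1$ be the number of branch points of $\Lambda_Z|\Lambda$, where those whose inertia is generated by a reflection count one half. We claim that
\begin{equation}\label{double}
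\nu(L')\ge2\nu\quad\text{for every prolongation }L'.
\end{equation}
In the cyclic case $\nu$ is the last upper break of $L$ by Corollary~\ref{count}, and the claim is the inequality $u_{i+1}\ge2u_i$. If $\widetilde\Gamma=D_{2^i}$, then $\nu=d_{i-1}+m-1$ by the same corollary. Comparing \eqref{herb} with its analogue over $\kappa((z))$ gives $\nu(L')=d_i+m-1$, and Lemma~\ref{breaks} applies. Put $\tilde\nu=\nu(\widetilde L)$.

\emph{Normalization.} The given prolongation of the generic fiber is generated by $\sqrt y$, with $y\in\Lambda_Z$ squarefree. Twisting by $\pi$ if necessary, we have $\bar y\ne0$. Let $P\in O_Z$ lift an Artin--Schreier class of $\widetilde L|L$. Then
\[y=G\theta^2(1+4P),\qquad G\in O^\times,\quad\theta\in O_Z^\times.\]
We may twist by $T-x_0$, where $x_0$ is the rational branch point, and remove square factors. So we may assume that $\ord\bar G\equiv\tilde\nu-\nu\pmod2$, and also that $\ord\bar G\in\{0,1\}$. Inertia groups in characteristic zero are cyclic, so $y$ does not vanish above branch points of reflection type. Counting ramification points gives
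\begin{equation}\label{degy}
\deg y+\delta\le g(\nu+1).
\end{equation}

We are still free to multiply $y$ and $G$ by a unit of $\Lambda$. We use this to arrange that
\[G=\Nm a+T\Nm b,\qquad a\in(O^\sharp)^\times,\quad b\in O^\sharp .\]
Every element of $\kappa((T))$ has the form $x^2+Tx'^2$, so successive approximation gives a solution modulo $4$. Multiplying by $1+T$ beforehand if necessary ensures that $\bar a\neq0$. Changing $(a,b)$ by $(2x,2x')$ changes the right side by $4(x^2+ax+Tx'^2+Tbx')$ modulo $4\pi$. The reductions of the expressions in parentheses cover $\kappa((T))/\bar G\kappa[[T]]$. What remains is a factor in $1+4\Lambda$ and a factor in $1+4\pi O$, and the latter is a square. For $p,q\in\Lambda^\sharp$ we now have
\begin{equation}\label{quat}
(\Nm p+T\Nm q)\,G=\Nm(p^*a+Tq^*b)+T\Nm(pb-qa).
\end{equation}
Put $j=\ord(\bar G/\bar a^2)$, and define
\[\mathcal I=\{x\in O^\sharp\mid\theta ax\in\Lambda_Z^\sharp+2O_Z^\sharp\},\qquad \mathcal M=\Lambda^\sharp+\Lambda^\sharp\,b/a+\varpi\mathcal I .\]

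\emph{The key estimate.} We claim that if $2x\in\mathcal M$ with $x\in(O^\sharp)^\times$, then
\begin{equation}\label{key}
j-2\ord\bar x\le\tilde\nu-\nu .
\end{equation}
By parity it suffices to prove this with $\tilde\nu-\nu+1$ on the right. Write $2x=pb/a-q+\varpi x'$ with $p,q\in\Lambda^\sharp$ and $x'\in\mathcal I$. Then $\theta(pb-qa)=2\xi-\lambda$, where $\lambda\in\varpi\Lambda_Z^\sharp$, $\xi\in O_Z^\sharp$ and $\bar\xi=\bar\theta\bar a\bar x$. Put $A=\Nm p+T\Nm q$ and $h=\theta(p^*a+Tq^*b)$. By \eqref{quat},
\[Ay-T\Nm\lambda\equiv\Nm h+4(Ph^2+T\xi^2)\pmod{4\varpi}.\]
The left side lies in $\Lambda_Z$. By Lemma~\ref{integral}, $h\in\Lambda_Z^\sharp+2J$ for some $J\in O_Z^\sharp$, and then
\begin{equation}\label{top}
\bar P\bar h^2+T\bar\xi^2+\bar J^2+\bar h\bar J\in\kappa[[Z]].
\end{equation}

Suppose that $\bar h=0$. Differentiating \eqref{top} shows that $\bar\xi^2\,dT/dZ$ has no pole. Since $\bar\xi^2=\bar y\bar a^2\bar x^2/\bar G$, the inequalities \eqref{degy} and \eqref{double} give $j-2\ord\bar x\le\nu+1\le\tilde\nu-\nu+1$.

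Suppose that $\bar h\ne0$. Then $\bar h^2=\bar A\bar y$, and $e=T\bar\xi^2/\bar h^2$ lies in $\kappa((T))$. Its pole order is the odd number $s=j-2\ord\bar x+\deg A-1$. Let $L'$ be the prolongation with class $\bar P+e$. By \eqref{top}, $\ell(L')+1\le\deg(Ay)$, so $\nu(L')\le\nu+\deg A$. In particular $\deg A\ge\nu$ by \eqref{double}. The extension defined by $e$ lies in $\widetilde LL'$, so $s\le\max(\tilde\nu,\nu+\deg A)$. Hence
\[j-2\ord\bar x\le\max(\tilde\nu+1-\deg A,\ \nu+1)\le\tilde\nu-\nu+1 .\]
This proves \eqref{key}.

\emph{Construction of the lift.} By \eqref{key} and Lemma~\ref{dual}, there are $p,q\in\Lambda^\sharp$ with
\[2\deg p+j\le\tilde\nu-\nu,\qquad pb/a\equiv q\pmod{2\varpi},\qquad p\mathcal I\subseteq\Lambda^\sharp+2O^\sharp .\]
Put $A_0=\Nm p+T\Nm q$ and $H=p^*a+Tq^*b$, and write $H=H_0+\varpi H_1$ with $H_0,H_1\in O$. Then $\Nm H\equiv A_0G\pmod{4\pi}$ and $H\equiv pG/a\pmod2$. Lemma~\ref{integral} applied to $\theta H$ gives $\theta H_1\in\Lambda_Z+2O_Z$, so $H_1/a\in\mathcal I$. Since $H^2=\Nm H+2\varpi HH_1$, we obtain
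\[H^2/G\equiv A_0+2\varpi\,pH_1/a\equiv A_1\pmod{4\varpi}\]
for some $A_1\in\Lambda^\sharp$, of degree $2\deg p+j$. Thus $A_1G$ is a square in $O^\sharp$, and the prolongation generated by $\sqrt{A_1y}$ has residue extension $\widetilde L$. By \eqref{degy} and \eqref{herb}, $\deg(A_1y)\le\ell(\widetilde L)+1$. Theorem~\ref{diff} finishes the proof.
\end{proof}

\begin{cor}\label{cyclic}
If $\zeta_N\in R$, then every $\Z/N$-extension of $\kappa[[T]]$ defined by a vector in standard form has a lift over $R[\pi^{2/N}]$ that is totally ramified at $T=0$.
\end{cor}

\begin{proof}
The first layer lifts by $y^2=1+4\tilde w_1$, where $\tilde w_1$ is a lift of $w_1$ of the same degree. This is branched at $T=0$. A Kummer extension is prolonged without new branch points by taking a further square root. Apply Proposition~\ref{step} $n-1$ times.
\end{proof}

\begin{cor}\label{small}
Let $\kappa$ be algebraically closed and let $\tau X=X+1$. Let $w\in W_n(\kappa[X])$ satisfy $w+\tau w\in\wp W_n(\kappa[X^2+X])$ and $\deg_Xw_i\le2e_i$, where $e_{i+1}\ge2e_i\ge0$. Then, over a finite extension $R$ of $R_0\otimes_{W(k)}W(\kappa)$, there is an identity
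\begin{equation}\label{alpha}
\alpha(X)=\alpha(-1-X)\,\Theta(\tilde w)\,U^N,\qquad \alpha(X)=\prod_j(1-s_jX)^{a_j}.
\end{equation}
Here $\tilde w\in W_n(R[X])$ lifts $w$, $U\in1+\pi R\{X\}$, $s_j\in\pi R$, and at most $e_i$ of the integers $a_j\ge0$ are not divisible by $2^i$.
\end{cor}

\begin{proof}
Put $w$ in standard form and delete its initial zero coordinates. The shortened vector still satisfies \eqref{dih}, because the corresponding coordinates of $c$ lie in $\mathbb F_2$ and can be removed by adding an element of $W_n(\mathbb F_2)$. If nothing remains, the extension of $\kappa((1/X))$ is trivial and we lift it trivially. Otherwise we have a dihedral extension of $\kappa((T))$, where $1/T=X^2+X$, and we lift it as follows.

Lift $\tau$ to $X\mapsto-1-X$. Choose another quadratic subextension, with break $u$, and lift it as in Corollary~\ref{cyclic}. The pullback of this lift to $R[[1/X]]$ has at most $2u$ branch points, and its reduction has break $2u-1$. So we have lifted the quotient $D_2$.

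To continue by Proposition~\ref{step}, we need a prolongation of the generic fiber at each stage. The obstruction is a class in the Brauer group of $\Frac\Lambda$. It splits over $\Frac O$, because the prolongation in characteristic two lifts to an unramified extension. So it is ramified only at branch points, and enlarging $R$ makes these rational and kills the residues there. By purity the class then lies in $\operatorname{Br}\Lambda=\operatorname{Br}\kappa=0$. A twist by an element of $\Lambda$ removes any new branch points.

Thus there is $f\in\Frac R[[1/X]]$ with $f\sim\Theta(\tilde w)$ in $\Frac O_{1/X}$, such that $y^N=f$ defines the lift. By Corollary~\ref{count}, the order of $f$ fails to be divisible by $2^i$ at no more than $2e_i$ points. Modulo $N$, the divisor of $f$ is anti-invariant under $\tau$. It vanishes modulo $N$ at the fixed points of $\tau$, since inertia groups are cyclic. After enlarging $R$, the function $f$ is therefore $\alpha(X)/\alpha(-1-X)$ times a unit and an $N$th power. Comparing outer factors gives \eqref{alpha} up to a constant in $1+\pi R$, of which we adjoin an $N$th root.
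\end{proof}

\section{Families of Lifts}\label{families}

For $1\le l\le n$, let $b(t;X)$ be the universal vector in which $b_i=0$ for $i<l$, and $b_i$ is a polynomial of degree at most $2^{i-l+1}$ without constant term for $i\ge l$. Here $t$ is the tuple of coefficients.

\begin{lem}\label{fam1}
After enlarging $R_0$, there are a ring $B_l=R_0[t^{1/2^a},1/\Delta]$ with $\Delta\in R_0[t]$ nonzero modulo $\pi_0$, and a congruence
\[\prod_jP_j(X)^{a_j}\equiv\Theta(b)\,U^N\pmod{N^3B_l[X]}\]
with $U\in1+\pi_0B_l[X]$, $a_j\ge0$, and $P_j\in1+\pi_0XB_l[X]$ of degree at most $\delta_j$. Moreover $N$ divides $\sum a_j\delta_j$, and $\sum_{2^i\nmid a_j}\delta_j$ is zero for $i<l$ and at most $2^{i-l+1}$ for $i\ge l$.
\end{lem}

\begin{proof}
Let $\kappa$ be the perfect closure of $k(t)$, and put $T=1/X$. For $i\geq l$, the first $i$ coordinates of $b$ define an extension with last break at most $2^{i-l+1}-1$. After adjoining $\pi_0^{2/N}$ to $R_0$, Corollary~\ref{cyclic} gives a lift over $R=R_0\otimes W(\kappa)$. Write it as $y^N=f$ with $f\sim\Theta(b)$, using Teichm\"uller lifts of $t$. Up to a unit and an $N$th power, $f$ is a product of powers $(T^{\delta_j}P_j)^{a_j}$ of distinct irreducible distinguished polynomials. The numerical assertions follow from Corollary~\ref{count} and \eqref{motzkin}. Comparing outer factors gives the congruence as an equality in $R\{X\}$. Modulo $N^3$ only finitely many coefficients occur, and the localization of $R_0[t^{1/2^\infty}]$ at $\pi_0$ is dense in $R$.
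\end{proof}

For $\varepsilon\in\{0,1\}^n$, put $e_0=0$ and $e_i=2e_{i-1}+\varepsilon_i$. Let $\tau X=X+1$ and $Y=X^2+X$. Let $\mathcal P_\varepsilon$ be the affine $k$-scheme of pairs $(w,c)$ satisfying $w+\tau w=\wp c$, where $w_i$ is a polynomial in $X$ of degree at most $2e_i$ and $c_i$ is a polynomial in $Y$ of degree at most $e_{i-1}$.

Write $w_i=p_i(Y)+Xq_i(Y)$. Equation \eqref{coord} determines $q_i$, as a polynomial of degree at most $2e_{i-1}$. If $\varepsilon_i=1$ there is no further condition. If $\varepsilon_i=0$, the coefficient of $Y^{2e_{i-1}}$ in $q_i$ must vanish, and this is a monic quadratic equation for the top coefficient of $c_i$. So $\mathcal P_\varepsilon$ is obtained from an affine space $\Spec k[t]$ by adjoining roots of at most $n$ monic quadratics.

\begin{lem}\label{fam2}
After enlarging $R_0$, there are a nonzero $\Delta\in k[t]$, a smooth $R_0$-algebra $B_\varepsilon$, and a finite surjective map $\Spec B_\varepsilon/\pi_0\to\mathcal P_\varepsilon[1/\Delta]$ with the following property. On each component, \eqref{alpha} holds modulo $N^3B_\varepsilon[X]$ for a lift $\tilde w$ of the universal $w$, some $s_j\in\pi_0B_\varepsilon$ and $U\in1+\pi_0B_\varepsilon[X]$, and exponents as in Corollary~\ref{small}.
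\end{lem}

\begin{proof}
We treat each irreducible component of $\mathcal P_\varepsilon$ separately. Apply Corollary~\ref{small} to its generic point, over the algebraic closure $\kappa$ of $k(t)$. Let $\mathfrak F$ be the closure of the field generated over $R_0$ by the Teichm\"uller lifts of $t$. By the lemmas of Hensel and Krasner, elements algebraic over $\mathfrak F$ are dense in $R$. So \eqref{alpha} has a solution modulo $N^3$ over the integers of a finite extension $\mathfrak L$ of $\mathfrak F$, whose residue field we may take to contain the function field of the component.

Epp's theorem \cite{Epp,Kuh} applies to an extension of complete discrete valuation rings in which the smaller residue field is the largest perfect subfield of the larger one. It states that the extension acquires ramification index one after a finite extension of the smaller ring. So, after enlarging $R_0$, we may assume that $\pi_0$ is a uniformizer of $\mathfrak L$. Lift a smooth affine model of the residue field of $\mathfrak L$ to a smooth $R_0$-algebra $B$. The completion of $B_{(\pi_0)}$ is then the ring of integers of $\mathfrak L$. After localizing $B$, the solution modulo $N^3$ is defined over $B$. Inverting a suitable $\Delta$ makes the map to $\mathcal P_\varepsilon[1/\Delta]$ finite.
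\end{proof}

From now on $R_0$, $\Theta$ and these finitely many families are fixed.

\section{Deformations in Characteristic Two}\label{defsec}

\subsection{Conventions on Bounds}

The letter $C$ denotes constants, not always the same, that depend on $n$ and the choices just fixed but not on the extension to be lifted. A number is \emph{bounded} if it is at most $C$. An element of a valued ring is \emph{bounded} if its valuation is at least $-C$.

In this section $\Lambda=k[[\mu,T]]$ and $v(\mu)=1$. To \emph{enlarge the base} is to replace $k[[\mu]]$ by an extension of bounded degree, again written $k[[\mu]]$. Two elements of $\Lambda$ are \emph{almost coprime} if the ideal they generate contains $\mu^C$. An element of $\Lambda\smallsetminus\mu\Lambda$ is \emph{moderate} if its Gauss valuation on every disc $v(T-x)\ge1$ is at most $C$. By concavity, its Gauss valuation on $v(T-x)\ge r$ is then at most $Cr$ for all $r\ge1$.

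\begin{lem}\label{order}
Let $h\in\Lambda\smallsetminus\mu\Lambda$ satisfy $v(h'(x))\le C$ at all its roots. Then $h$ is moderate, and the integral closure of $\Lambda/h$ lies in $\mu^{-C}(\Lambda/h)$. An element $g\in\Lambda$ is almost coprime to $h$ if and only if $v(g(x))\le C$ at all roots of $h$.
\end{lem}

\begin{proof}
If $x$ is the root nearest to a point $t$, then $v(h(t))\le v(h'(x))+v(t-x)$. So $h$ is moderate. The element $\mu^C/h'$ is integral over $\Lambda/h$, and $h'$ multiplies the integral closure into $\Lambda/h$. This proves the second claim, and applying it to $\mu^C/g$ proves the third.
\end{proof}

\subsection{The Deformation}

Fix a $D_N$-extension of $k((T))$. Let $\bar Q,\bar w,\bar c,m,d_i$ be its data from Section~\ref{dihsec}, with $\bar w$ in standard form. Put $d_0=0$, and write
\[d_i=2d_{i-1}+2f_i+\varepsilon_i,\qquad f_i\ge0,\quad\varepsilon_i\in\{0,1\}.\]
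For $Q\in T\Lambda$ lifting $\bar Q$, the ring $\Lambda[z]/(z^2+Qz+T)=k[[\mu,z]]$ has the involution $\tau z=z+Q$, and $dT/dz$ is $Q$ times a unit. Given $h_i,p_i,q_i,\xi_i\in\Lambda$ with $\bar h_i=T^{f_i}$, put
\[E_0=1,\qquad E_i=T^{\varepsilon_i}(E_{i-1}h_i)^2,\qquad w_i=\frac{p_i+q_iz}{E_i},\qquad c_i=\frac{\xi_i}{E_{i-1}h_i}.\]

\begin{prop}\label{deform}
These elements can be chosen so that, with $H=h_1\cdots h_n$, the following hold.
\begin{enumerate}
\item The vectors $w,c$ reduce to $\bar w,\bar c$, and $w+\tau w=\wp c$.
\item We have $v(Q'(0))\le C$, and $v(H'(x))\le C$ and $v(Q(x))\le C$ at each root $x$ of $H$.
\item For each root $x$ of $H$, the polynomial $z^2+Q(x)z+x$ splits over $k((\mu))(x)$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $Q_i=Q/T^{\varepsilon_i}$ and $\rho_i=E_{i-1}^2r_i$. Since $r_i$ is isobaric and symmetric, $\rho_i$ is a polynomial in $T$, $Q$ and the data of index less than $i$. Equation \eqref{coord} becomes
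\begin{equation}\tag{$*_i$}
\xi_i^2+E_{i-1}h_i\xi_i+\rho_ih_i^2=q_iQ_i .
\end{equation}
Modulo $\mu$ we have $\bar E_i=T^{d_i}$, and the given extension provides a solution. In it $\bar q_i$ is a unit, and $\bar\xi_i\in k[[T]]$ because the equation is monic. By Lemma~\ref{breaks}, $\ord\bar\rho_i=1$ for $i\ge2$.

We take $p_i=\bar p_i$ and construct the rest by induction. After stage $i$, conditions (1)--(3) will hold for the indices up to $i$. In addition, $Q$ will be moderate and of the form
\begin{equation}\label{shape}
Q=u\,L\,S^{2^{n-i}} .
\end{equation}
Here $u$ is a unit, $L$ is a product of boundedly many pairwise almost coprime distinguished linear polynomials, one of which is $T$, and $S$ is almost coprime to $L$.

In Steps 1--3 we find $\theta\in\mu^{-C}\Lambda$ with $\theta^2+E_{i-1}\theta+\rho_i\in Q_i\Lambda[1/\mu]$, together with a lift $(\xi,h)$ of $(\bar\xi_i,\bar h_i)$ in the module
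\[\mathcal N=\{(\xi,h)\in\Lambda^2\mid\xi\equiv\theta h\bmod Q_i\Lambda[1/\mu]\}.\]
Every such lift solves $(*_i)$, with $q_i$ lifting $\bar q_i$. Steps 4 and 5 adjust it within $\mathcal N$.

\emph{Step 1: the case $i=1$.} Here $\bar\xi_1(\bar\xi_1+\bar h_1)=\bar q_1\bar Q_1$. Lift the two factors on the left to elements $\beta,\gamma$ of the form
\[(\text{unit})\cdot(T^j+a\mu)^{2^{n-1}}\prod_s(T+a_s\mu).\]
We use fewer than $2^{n+1}$ linear factors, and either $j\ge3$ is odd and $a\neq0$, or the factor involving $j$ is absent. Choose all constants in $\beta$ and $\gamma$ to be distinct elements of $k$, with one $a_s$ equal to zero if and only if $\varepsilon_1=0$. Any two of the polynomials $T^j+a\mu$ and $T+a_s\mu$ generate an ideal containing $\mu$, and each is moderate by Lemma~\ref{order}. Put $Q=T^{\varepsilon_1}\beta\gamma/\bar q_1$. Take $\theta\equiv0\bmod\beta$ and $\theta\equiv1\bmod\gamma$, and $(\xi,h)=(\beta,\beta+\gamma)$.

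\emph{Step 2: the root $\theta$ for $i\ge2$.} We perturb $Q$ so that the required root exists. Write $E=E_{i-1}$. By induction $E$ is almost coprime to $Q/T$, say $\mu^c\in(E,Q/T)$ with $c\ge1$. Then $\eta=\mu^cT$ lies in $(E,Q)$. Let $B$ be a large bounded integer, let $r=2^{n-i}$, and put
\[S^*=S^2+\eta^BES+\eta^{2B}\rho_i,\qquad Q^*=uL(S^*)^r .\]
Then $Q^*\equiv Q\pmod{T\eta^B}$. For large $B$, passing to $Q^*$ preserves moderation, the almost coprimality statements, the relation $\mu^c\in(E,Q/T)$, and (2). It preserves (3) by Hensel's lemma.

We restore $(*_l)$ for $l=1,\dots,i-1$ in turn, keeping $h_l$ fixed. Suppose that the error in $(*_l)$ is $\eta^se$ with $s\ge3$. Write $\eta=aE_{l-1}h_l+bQ_l^*$ with $a,b\in\Lambda$. Adding $(a\eta x,b\eta x)$ to $(\xi_l,q_l)$ removes the error if $x+a^2x^2=\eta^{s-2}e$, and this has a solution $x\in\eta^{s-2}\Lambda$. Each equation thus costs one power of $\eta$, and the new $\rho_i^*$ is congruent to $\rho_i$ modulo $\eta^{B-n}$.

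In $\Lambda[1/\mu]/(S^*)^r$ the elements $\eta$ and $E$ have inverses with bounded denominators. Put
\[\vartheta=\frac S{\eta^BE},\qquad\omega=\frac{S^*}{(\eta^BE)^2},\qquad\omega'=\frac{\rho_i+\rho_i^*}{E^2}.\]
Then $\vartheta^2+\vartheta+\rho_i^*/E^2=\omega+\omega'$. Here $\omega^r=0$, and $\omega'$ comes from $\mu\Lambda$ if $B\ge n+3$. So
\[\theta=E\Bigl(\vartheta+\sum_{s\ge0}\omega^{2^s}+\sum_{s\ge0}\omega'^{\,2^s}\Bigr)\]
is a root of $\theta^2+E\theta+\rho_i^*$ modulo $(S^*)^r$, with bounded denominator. At the boundedly many roots of $L$, this monic quadratic acquires roots after enlarging the base. The Chinese remainder theorem gives a root $\theta\in\mu^{-C}\Lambda$ modulo $Q^*$. We now drop the stars, so that \eqref{shape} holds.

\emph{Step 3: the lift $(\xi,h)$ for $i\ge2$.} Put $m'=m-\varepsilon_i$. The quotient $\Lambda^2/\mathcal N$ is a lattice in $\Lambda[1/\mu]/Q_i$, so it is free of rank $m'$ over $k[[\mu]]$. Hence the image of $\mathcal N$ in $k[[T]]^2$ has colength $m'$. On this image the form $\xi^2+\bar Eh\xi+\bar\rho_ih^2$ is divisible by $T^{m'}$. Since $\ord\bar\rho_i=1$ and $\ord\bar E\ge1$, the order of the form is $\min(2\ord\xi,\,2\ord h+1)$. So the pairs on which it is divisible by $T^{m'}$ also form a submodule of colength $m'$. The two submodules therefore coincide, and $(\bar\xi_i,\bar h_i)$ lifts to $\mathcal N$.

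\emph{Step 4: making $h$ a norm.} After adjoining $\sqrt\mu$ to the base, we can write $h=T^{f_i}+U^2+TV^2$ with $U,V\in\mu\Lambda$. Put $g_0=z^{f_i}+U+Vz$. Traces are divisible by $Q$, so $g_0\,\tau g_0\equiv h\pmod{\mu Q}$. Choose a bounded $C_0\ge1$ with $\mu^{C_0}\theta\in\mu\Lambda$. For $a,b\in k$ put
\[g=g_0+\mu^{C_0}(a+bz),\qquad h_i=g\,\tau g .\]
Then $h_i\equiv h$ modulo $(\mu Q,\mu^{C_0})$. Hence $(\xi_i,h_i)\in\mathcal N$ for some $\xi_i\equiv\xi\pmod\mu$.

\emph{Step 5: choosing $a$ and $b$.} The roots of $g$ lie in the set $v(g_0)\ge C_0$. This set is a finite disjoint union of discs $v(z-z_0)\ge s$ with $s\le C_0$. Write $g=U_1+V_1z$ with $U_1,V_1\in\Lambda$. For all but finitely many $b$, both $dg/dz$ and $V_1$ have Gauss valuation at most $C_0$ on each of these discs. Fix such a $b$. The image of each disc under $T$ contains a disc $v(T-x)\ge2C_0$, and $Q,h_1,\dots,h_{i-1}$ are moderate. Therefore
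\[F=(dg/dz)\,V_1\,Q\,h_1\cdots h_{i-1}\]
has Gauss valuation at most $C$ on each disc.

The function $F$ does not depend on $a$, and $g/\mu^{C_0}$ has constant reduction on each maximal open subdisc. So for all but finitely many $a$, no such subdisc contains both a root of $g$ and a root of $F$. Then $v(F(z_0))\le C$ at each root $z_0$ of $g$. The roots of $h_i$ are the points $x=T(z_0)$, and
\[h_i'(x)\,\frac{dT}{dz}(z_0)=\frac{dg}{dz}(z_0)\,V_1(x)\,Q(x),\qquad z_0=U_1(x)/V_1(x).\]
The first identity and Lemma~\ref{order} give (2), and the second gives (3).
\end{proof}

\section{Main Theorem}\label{mainsec}

\subsection{Dihedral Groups}

\begin{thm}\label{dihmain}
There is an integer $M_0$ such that every $D_N$-extension of $k[[T]]$ lifts over every finite extension $R$ of $R_0$ of degree $M\ge M_0$.
\end{thm}

\begin{proof}
Take the deformation of Proposition~\ref{deform}. None of the constants below depends on $M$.

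\emph{Principal parts.} By (3), we can choose one point of the $z$-disc above each root of $h_l$, compatibly with conjugation over $k((\mu))$. Call these the \emph{centers of level $l$}. They are the roots of a distinguished polynomial $g_l\in k[[\mu]][z]$ of degree $f_l$, and $v(g_l')\le C$ at each of them by (2). The poles of $w$ and $c$ lie among the centers $x$, their conjugates $\tau x$, and $z=0$. By (2) there is a bounded integer $C_1>v(Q'(0))$ such that the discs $v(z-x)\ge C_1$ about all these points are disjoint, and $E_n$ has Gauss valuation at most $C$ on each. Hence all principal parts of $w$ and $c$ have bounded coefficients.

Let $b_x$ be the principal part of $w$ at $x$. If $x$ is a center of level $l$, then $b_x=b(t_l(x);1/(z-x))$ in the notation of Lemma~\ref{fam1}, for a tuple $t_l$ in $k((\mu))[z]/g_l$. Let $c_*$ be the sum of the principal parts of $c$ at the points $\tau x$. Since $w=\wp c-\tau w$, we have
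\begin{equation}\label{decomp}
w=w^{\rm reg}+b_0+\sum_{x\text{ a center}}(b_x-\tau b_x)+\wp c_*
\end{equation}
with $w^{\rm reg}\in W_n(k[[\mu,z]][1/\mu])$. Every term is bounded for the $\mu$-adic valuation, since bounds survive Witt sums of any length.

The function $X_0=z/Q$ satisfies $\tau X_0=X_0+1$, and $1/X_0$ is a coordinate on the disc $\mathcal D\colon v(z)\ge C_1$. The splitting of Laurent series at $0$ into polynomials in $X_0$ and series vanishing at $0$ is $\tau$-equivariant. So the polynomial components $(w^0,c^0)$ of $(w,c)$ form a point of $\mathcal P_\varepsilon$ with bounded coordinates. Moreover
\begin{equation}\label{decomp0}
w^0(X_0)=b_0+r^0,
\end{equation}
where $r^0$ is regular and bounded on $\mathcal D$.

\emph{General position.} Let $\Delta$ be a fixed nonzero polynomial over $k$, and let $t$ be any tuple. As a polynomial in $a$, $\Delta(t+\mu^{C_2}a)$ has a coefficient of valuation $C_2\deg\Delta$. So its value has valuation at most $C_2\deg\Delta$ for a general tuple $a$ over $k$. We apply such a translation to each $t_l$ and to the free coordinates of $(w^0,c^0)$. The remaining coordinates of $(w^0,c^0)$ are roots of monic quadratics, and they follow along after enlarging the base. For a large bounded $C_2$, equation \eqref{decomp} remains true up to a vector whose coordinates have positive valuation, and so does \eqref{decomp0} for the Gauss valuation of $\mathcal D$.

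We may thus assume that the polynomials $\Delta$ of Lemmas~\ref{fam1} and~\ref{fam2} have valuation at most $C$ at our points. Enlarge the base once more. Then $(w^0,c^0)$ comes from a $k((\mu))$-point of $B_\varepsilon/\pi_0$, whose coordinates are bounded by finiteness. Since $g_l$ is separable, adjoining $\mu^{1/2^a}$ puts $t_l^{1/2^a}$ in $k((\mu))[z]/g_l$. By Lemma~\ref{order}, both $t_l^{1/2^a}$ and $1/\Delta(t_l)$ lie in $\mu^{-C}k[[\mu]][z]/g_l$.

\emph{Passage to characteristic zero.} Let $K=\Frac R$, normalize $v(\pi)=1$, and identify $R/\pi_0$ with $k[\mu]/\mu^M$ by $\pi\mapsto\mu$. To a bounded element $\mu^{-C}a$ we associate $\pi^{-C}\tilde a$, where $\tilde a$ lifts $a\bmod\mu^M$. We mark such \emph{transfers} by a tilde. A polynomial identity of bounded degree among bounded elements holds for their transfers up to an error of valuation at least $M-C$. For large $M$, Lemma~\ref{theta}(2) applies to all vectors below, and by Lemma~\ref{theta}(1) the errors do not affect $\Theta$ modulo $N$th powers.

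Take $\tilde Q\in TR[[T]]$. The quadratic layer is lifted by $R[[z]]=R[[T]][z]/(z^2+\tilde Qz-T)$, with $\tau z=-\tilde Q-z$.

Transfer $g_l$ to a distinguished polynomial $\tilde g_l$, and $t_l^{1/2^a}$ to a tuple in $\pi^{-C}R[z]/\tilde g_l$. Let $K_1$ be the splitting field of the $\tilde g_l$. Each root $x$ of $\tilde g_l$ gives a $K_1$-point of $B_l$ with bounded coordinates, and so a vector $\tilde b_x$ and a function
\[\varphi_x=\prod_jP_j\bigl(1/(z-x)\bigr)^{a_j}.\]
For large $M$, the specialized $P_j$ and $U$ still reduce to $1$. Hence $\varphi_x\sim\Theta(\tilde b_x)$ in $K_1\Frac O_z$, by Lemma~\ref{fam1}. The sum $\sum_x\tilde b_x$ is a transfer of $\sum_xb_x$, whatever the number of centers. Indeed, after scaling the $i$th coordinates by $\pi^{2^iC}$, the coordinates of the sum are symmetric polynomials in the roots of the $\tilde g_l$ with coefficients in $O_z$, and their formation commutes with reduction modulo $\pi_0$.

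Since $B_\varepsilon$ is smooth, Newton's method corrects the transfer of our point of $B_\varepsilon/\pi_0$ to a $K$-point, by an amount of valuation at least $M-C$. This gives $\alpha$ as in \eqref{alpha}, with $v(s_j)\ge M-C$. Put $\tilde X_0=z/\tilde Q$, so that $\tau\tilde X_0=-1-\tilde X_0$, and put $z'=z/\pi^{C_1}$. By Lemma~\ref{fam2} and \eqref{decomp0},
\[\alpha(\tilde X_0)/\alpha(\tau\tilde X_0)\sim\Theta(\tilde b_0)\,\Theta(\tilde r^0)\quad\text{in }\Frac O_{z'}.\]
Here $\Theta(\tilde r^0)$ is a unit of $R[[z']]$. Let $z_j$ be the point of the open $z'$-disc where $\tilde X_0^{-1}=s_j$, and let $\tau z_j$ be its conjugate. Comparing outer factors gives
\[\varphi_0:=\prod_j\Bigl(\frac{z-z_j}{z-\tau z_j}\Bigr)^{a_j}=\Theta(\tilde b_0)\,U_0^N\]
with $U_0\in1+\pi z'^{-1}R\{z'^{-1}\}\subseteq O_z^\times$.

\emph{The lift.} Define
\[f=\Theta(\tilde w^{\rm reg})\,\varphi_0\prod_x\varphi_x/\tau\varphi_x\ \in\ \Frac R[[z]] .\]
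By \eqref{decomp} and Lemma~\ref{theta}, $f\sim\Theta(\tilde w)$ in $K_1\Frac O_z$, where $\tilde w$ is integral and reduces to $\bar w$. The extension $K_1\Frac O_z|\Frac O_z$ has group $\operatorname{Gal}(K_1|K)$. By Kummer theory, multiplying $f$ by an element of $K^\times$ therefore makes $f\sim\Theta(\tilde w)$ hold in $\Frac O_z$. So $y^N=f$ has the required residue extension.

The number of points at which the order of $f$ is not divisible by $2^i$ is at most
\[2e_i+2\sum_{l\le i}2^{i-l+1}f_l=2d_i .\]
By Corollary~\ref{count} and Lemma~\ref{breaks}, $y^N=f$ lifts the cyclic extension of $k[[z]]$.

Finally, $f\,\tau f$ has no zeros or poles on the disc, and $f\,\tau f\sim1$ in $\Frac O_z$ by \eqref{dih}. By \eqref{motzkin} it is an $N$th power in $\Frac R[[z]]$. So the lift is Galois over $R[[T]]$, of degree $2N$. Since $\pi$ is inert, its group maps isomorphically onto the group $D_N$ of the reduction.
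\end{proof}

\subsection{The Group $A_4$}

\begin{prop}\label{a4}
Every $A_4$-extension lifts over every finite extension $R$ of $W(k)$ of degree at least three.
\end{prop}

\begin{proof}
Write the tame layer as $k((T))|k((T^3))$, with $\sigma T=\omega T$ for a primitive cube root of unity $\omega$. The wild layer is generated by a class $\phi$ in standard form and its conjugates. As $\phi+\sigma\phi+\sigma^2\phi=0$, no exponent in $\phi$ is divisible by three. Write $\phi=T^{1-2d}\bar U^2$, with $U\in R[T]$ and $\bar U(0)\ne0$. Then $d\equiv r\pmod3$ for some $r\in\{0,1\}$.

Let $S^2=T$ and $\sigma S=\omega^2S$. Put
\[g=S^d+\pi S^r+\pi S^{r+3}=g_0(T)+Sg_1(T),\]
so that $\sigma g=\omega^{2d}g$. We claim that $\pi^2\in(g_0,g_1)$. If $d-r$ is odd, one of the $g_i$ is $\pi$. If $d=1$, one is a unit. Otherwise they are $T^j+\pi$ and $\pi T^{r+1}$ with $j\ge3$. This proves the claim, so $2\in\pi(g_0,g_1)$. Thus there is $h\in\pi R[S]$ such that the odd part of $g(-S)h(S)$ is $2S$. Passing to an eigencomponent, we may assume that $\sigma h=\omega^{2-2d}h$.

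Let $A\in R[[T]]$ be the norm of $g+Uh$. It has degree $d$. We have $\sigma(g+Uh)=\omega^{2d}(g+U_1h)$ with $U_1=\omega^{2-4d}\sigma U$. Hence
\[A\,\sigma A=\omega^{4d}\bigl(Q^2-4T(U_1-U)^2\bigr)\]
for some $Q$ with $\bar Q=T^d$. So $\sqrt{A\,\sigma A}$ has residue class $T^{1-2d}(\bar U+\bar U_1)^2=\phi+\sigma\phi$. This square root and its conjugates generate a Klein four extension of $R[[T]]$, Galois over $R[[T^3]]$, with the given residue extension. It has at most $3d$ branch points, so its different has degree at most $6d$. The different of the wild layer has degree $6d$, and Theorem~\ref{diff} applies.
\end{proof}

\subsection{Proof of Main Theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Theorem~\ref{dihmain} and Proposition~\ref{a4} leave only the groups $\Z/2^ns$ with $s$ odd. Lift the wild quotient, if any, by Corollary~\ref{cyclic}, and adjoin $T^{1/s}$. Over $k((T^{1/s}))$ the breaks become $su_i$, and the numbers of branch points become $su_i+1$. So Corollary~\ref{count} applies.
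\end{proof}

\begin{cor}
For a finite group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ is an Oort group for $k$.
\item Each cyclic-by-$2$ subgroup of $G$ is cyclic, a dihedral $2$-group, or $A_4$.
\item All faithful $G$-actions on smooth proper $k$-curves, of all genera, lift over one finite extension of $W(k)$.
\end{enumerate}
\end{cor}

\begin{proof}
The cyclic-by-$2$ subgroups of an Oort group are local Oort groups \cite[Theorem 2.4]{CGH08}, so (1) implies (2) by \cite{CGH11,BrW}. Theorems~\ref{main} and~\ref{lg} show that (2) implies (3), and (3) implies (1) by definition.
\end{proof}

\subsection{A Lower Bound for $D_4$}

By analogy with \cite{GM}, one might expect that $W(k)[\zeta_N]$ can serve as $R_{D_N}$. This is false for $N=4$. Extensions with the breaks below exist by the classification in \cite{Wea}.

\begin{prop}\label{lower}
No $D_4$-extension with upper breaks $(5,5,10)$ lifts over an extension $R$ of $W(k)$ of degree at most two.
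\end{prop}

\begin{proof}
Suppose that a lift exists. We may assume that $R$ has degree two. All three quadratic subextensions have break $5$, so their lifts have six branch points each. The two over which the lift is not cyclic are given by $s_i^2+Q_is_i=P_i$, where $s_i$ is a parameter, $\deg Q_i=3$ and $\deg P_i=1$. Their discriminants $F_i=Q_i^2+4P_i$ share a distinguished cubic factor $A$. Because they lie in a $D_4$-extension, the quaternion algebra $(F_1,F_2)$ splits. Let $x$ be the class of $T$ modulo $A$, and put $p_i=Q_i(x)/2$, so that $p_i^2=-P_i(x)$. Taking the tame symbol along $A$ shows that
\[-G_1G_2\ \text{ is a square, where }\ G_i=F_i'(x)/4=P_i'(x)+p_iQ_i'(x).\]

Choose the coordinate $T=-P_1$, and put $s=-p_1$, so that $s^2=x$. Then $\mathcal O=R[s]$ is defined by a distinguished cubic $s^3+a_2s^2+a_1s+a_0$, and $R[x]=R+Rs^2+R(a_0-a_1a_2)s$. Since $Q_1\in(A,\pi)$, we have $2s\in\pi R[x]$, that is, $\pi s\in R[x]$. So the cubic is Eisenstein. Hence $\mathcal O$ is a discrete valuation ring with $\mathcal O/2=k[s]/s^6$.

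We now work modulo $2$, with the derivation $\partial=d/ds$. We have $\partial x=0$, and $\partial\pi$ is $s^2$ times a unit. Write elements of $R[[T]]/2$ as $F^{(0)}+\pi F^{(1)}$ with $F^{(0)},F^{(1)}\in k[[T]]$. From $\partial P_i(x)=0$ and $Q_i(x)=0$, we find that $T^2$ divides $P_i^{(1)}$ and $Q_i^{(1)}$. It then divides their derivatives too. Hence $\partial P_i'(x)=0$ and $Q_i'(x)=q_is^4$, where $q_i$ is the leading coefficient of $\bar Q_i$.

Let $c_i^2$ be the leading coefficient of $\bar P_i$. Then $p_i\equiv c_is\pmod{s^2}$, and so
\[\partial G_i/G_i\equiv(q_i/c_i)\,s^4\pmod{s^5}.\]
As $\partial(G_1G_2)=0$, we get $q_1/c_1=q_2/c_2$. The Artin--Schreier classes $\bar P_i/\bar Q_i^2$ therefore have the same coefficient of $T^{-5}$. The third quadratic subextension then has break less than $5$, a contradiction.
\end{proof}

\begin{remark}
The rings obtained above are explicit for cyclic groups and for $A_4$. For dihedral groups they are not, because Lemma~\ref{fam2} rests on Epp's theorem and we have not estimated $M_0$. We have not determined the smallest possible ring, even for $D_4$.
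\end{remark}

\end{document}
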